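# Adiabatic Limit, Instanton Correction, and Theta Function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi\colon X\to B$ be a holomorphic Lagrangian fibration, with arbitrary singular fibers, and let $g^t$ be an adiabatic family of hyperkähler metrics on $X$. Such families exist on all Lagrangian fibrations of compact irreducible hyperkähler manifolds and on Hitchin's moduli spaces. We determine how far the associated Kähler polarizations are from being invariant along the fiber. First, near every fiber, the metric is invariant up to an exponentially small error under every torus generated by action variables. Second, along the smooth fibers it is exponentially close to a semi-flat metric, at a rate given by an explicit distance to the discriminant. Third, near a class of singular fibers which includes the nodal ones, we prove in every dimension the instanton formula of Gaiotto–Moore–Neitzke for mutually local charges, again with an exponentially small error. In particular, our rate is sharp. As an application, the Gaussian theta functions on smooth Bohr–Sommerfeld fibers are exponentially close to holomorphic sections.

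## 1 Introduction

In this paper we study the adiabatic limit of the Kähler polarizations defined by hyperkähler metrics. We make no assumption on the singular fibers unless it is stated.

### 1.1 Background and motivation

A basic problem of geometric quantization is to compare Kähler polarizations with the real polarization defined by a Lagrangian fibration. One approach, used for toric varieties in [BFMN], is to deform the complex structure until the fibers collapse. Yoshida [Y] carried this out for non-singular Lagrangian torus fibrations on complete bases. He assumes that the complex structure is *invariant along the fiber*. The Cauchy–Riemann equation then separates into Fourier modes, and its solutions are theta functions which concentrate on the Bohr–Sommerfeld fibers. See also [HY].

When there are singular fibers, a natural source of polarizations is hyperkähler geometry. If $\Omega$ is a holomorphic symplectic form, each compatible hyperkähler metric defines a Kähler polarization of $\omega=\operatorname{Re}\Omega$. Hattori [Ha] studied their adiabatic limit for K3 surfaces with nodal fibers. These polarizations are not explicit, and in general they are not invariant along the fiber. We are thus led to ask how large the failure of invariance is, and what its leading term is.

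Physics predicts an answer. According to Ooguri–Vafa [OV] and Gaiotto–Moore–Neitzke [GMN], the metric is a fiber-invariant *semi-flat* metric plus a series of *instanton corrections*. A charge $\gamma$ with period $Z_\gamma$ contributes Fourier modes along the fiber whose amplitudes are given by the Bessel functions $K_0(2\pi \ell t|Z_\gamma|)$, $\ell\ge1$. Here $t$ is the adiabatic parameter.

For K3 surfaces with nodal fibers, Gross–Wilson [GW] obtained an exponentially accurate approximation by gluing. Further results in real dimension four are in [CVZ, SZ]. For compact manifolds of higher dimension, convergence away from the singular fibers was proved in [GTZ, TZ], and polynomial estimates in [DJZ, HT]. For Hitchin's moduli spaces, polynomial decay along the smooth fibers was proved in [MSWW], and exponential decay in [DN, F, Mo]. The predicted exponent was reached on the Hitchin section [DN] and for the four-punctured sphere [FMSW]. Local models built from the equations of [GMN] are studied in [FZ]. To our knowledge, exponential decay was not known for compact manifolds of higher dimension, and the instanton term had not been identified in higher dimension in either setting.

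### 1.2 Main theorems

Let $(X,I,\Omega)$ be a connected holomorphic symplectic manifold of complex dimension $2n$, with a Kähler form $\kappa_X$. Let $\pi\colon X\to B$ be a proper holomorphic surjection onto a normal complex space. We assume that the fibers are connected and that the smooth ones are Lagrangian. We write $B^0$ for the set of smooth points of $B$ which are regular values, and put $\Delta=B\smallsetminus B^0$.

**Definition 1.1.** A family $\{\kappa_t\}_{t\ge t_0}$ of Kähler forms on $(X,I)$ is *adiabatic* if the following conditions hold.

- (A1) $\kappa_t$, $\operatorname{Re}\Omega$, $\operatorname{Im}\Omega$ are the three Kähler forms of a hyperkähler metric $g^t$.
- (A2) Locally over $B$, the form $\kappa_t-t^{-1}\kappa_X$ is $dd^c$-exact.
- (A3) If $f$ is holomorphic on $U\subset B$ and $U'\Subset U$, then $|d(f\circ\pi)|^2_{g^t}=O(t^{-1})$ on $\pi^{-1}(U')$.

We verify these conditions in our two main examples in Section 2.1. The polarization of $\omega=\operatorname{Re}\Omega$ is the complex structure $J^t$ defined by $g^t=\omega(\cdot,J^t\cdot)$. Hence every estimate for $g^t$ is also one for $J^t$.

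A holomorphic function $f$ on $U\subset B$ defines a real vector field $\xi_f$ by $\iota_{\xi_f}\Omega=-d(f\circ\pi)$. We call $f$ *periodic* if the time-one map of $\xi_f$ is the identity. Finitely many periodic functions generate a holomorphic torus action on $\pi^{-1}(U)$. Our first theorem holds near an arbitrary fiber.

**Theorem 1.2.** *Let $T$ be a torus generated by periodic functions on a Stein open set $U\subset B$, and let $\bar\kappa_t$ be the $T$-average of $\kappa_t$. Then $\kappa_t=\bar\kappa_t+dd^c\psi_t$ for a smooth function $\psi_t$ of $T$-average zero. For each $U'\Subset U$ there is $c>0$ such that*
$$\sup_{\pi^{-1}(U')}|\psi_t|=O(e^{-ct}),\qquad \|\mathcal L_\xi g^t\|_{L^2(\pi^{-1}(U'),g^t)}=O(e^{-ct})\quad(\xi\in\operatorname{Lie}T).$$

Over $B^0$ there is a semi-flat hyperkähler metric with Kähler form
$$\kappa^{\rm sf}_t=t^{-1}\kappa_0+t\,\pi^*\kappa_G .$$
Here $\kappa_0$ is flat on the fibers, and $\kappa_G$ is the Kähler form of the special Kähler metric $G$ on $B^0$. The Fourier modes on the fiber over $b$ are indexed by a lattice of *charges* $\Lambda_b^\sharp\subset T_b^*B$. These objects are defined in Section 2. We put
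$$\operatorname{sys}(b)=\min\{|\gamma|_G : 0\ne\gamma\in\Lambda^\sharp_b\},\qquad m(b)=\sup_{A}\operatorname{dist}(b,B^0\smallsetminus A),$$
where $A$ runs over the compact subsets of $B^0$ and the distance is that of the metric $\operatorname{sys}^2G$. Thus $m(b)$ is the distance from $b$ to the boundary of $B^0$ in this metric.

**Theorem 1.3.** *Over $B^0$ we have $\kappa_t=\kappa_t^{\rm sf}+dd^c\varphi_t$, where $\varphi_t$ has the following property. For $b\in B^0$ and $\mu<m(b)$, there is a neighborhood $D$ of $b$ such that, for every $k$,*
$$\|\varphi_t\|_{C^k(\pi^{-1}(D))}=O(e^{-2\pi\mu t}).$$

Next we describe the correction. We call a smooth point $b_0$ of $B$ *toric* if there are periodic coordinates $z_1,\dots,z_n$, centered at $b_0$, with two properties. They generate an effective action of $T=\mathbb R^n/\mathbb Z^n$, and the orbits in the smooth fibers are isotropic for $\kappa_0$. The latter property is the mutual locality of [GMN]. Nodal fibers give toric points (Example 5.1).

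For $a\in\mathbb R^n$, put $z_a=a\cdot z$ and $\xi_a=\xi_{z_a}$. Let $\Gamma$ be the lattice of those $\gamma\in\mathbb R^n$ for which $d\operatorname{Re}z_\gamma$ is a charge. Let $Y$ run over the components of complex codimension two of the fixed sets of circles in $T$. Let $\delta_Y\in\mathbb Z^n$ and $\gamma_Y\in\Gamma$ be primitive vectors in the direction of the circle which fixes $Y$. We put
$$\nu_Y=\frac{\operatorname{vol}(Y\cap\text{a general fiber meeting }Y)}{\operatorname{vol}(\text{a smooth fiber})},$$
with both volumes computed by $\kappa_X$.

The $T$-average of $g^t$ has the Gibbons–Hawking form
$$\bar g^t=t^{-1}\sum_{i,j}\bigl(V_{ij}\,dy_i\,dy_j+(V^{-1})_{ij}\,\Theta_i\Theta_j\bigr)+t\sum_{i,j}W_{ij}\,dz_i\,d\bar z_j .\tag{1.1}$$
Here $y$ is the torus-valued moment map of $t\bar\kappa_t$, $\Theta$ is the connection form, and $V,W$ are matrix functions of $(z,y)$. We write $G$ also for the matrix of the special Kähler metric in the coordinates $z$. Define
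$$V^{\rm inst}=G+\sum_Y\frac{\nu_Y}{\pi}\,\delta_Y\otimes\delta_Y\sum_{\ell\ge1}K_0\bigl(2\pi\ell t|z_{\gamma_Y}|\bigr)\cos\bigl(2\pi\ell\,\gamma_Y\cdot(y-y(Y))\bigr).\tag{1.2}$$
The number $\gamma_Y\cdot y(Y)\in\mathbb R/\mathbb Z$ is well defined, because $\gamma_Y\cdot y$ is constant on $Y$. Formula (1.2) is the one predicted in [GMN, Section 4].

**Theorem 1.4.** *A toric point has a neighborhood $U'$ for which there is $c>0$ with the following property. Over each compact set $A\subset U'\smallsetminus\Delta$, and for every $k$,*
$$\|g^t-\bar g^t\|_{C^k}+\|V-V^{\rm inst}\|_{C^k}+\|W-V^{\rm inst}\|_{C^k}=O(e^{-ct}).$$
*The constant $c$ does not depend on $A$ or $k$.*

Since $c$ is independent of $A$, the instanton terms dominate the error near the discriminant. This shows that Theorem 1.3 is sharp.

**Corollary 1.5.** *Suppose that the critical set of $\pi$ near the fiber over a toric point $b_0$ is a single $Y$. Put $\delta=\delta_Y$ and $\gamma=\gamma_Y$. For all $b\in B^0$ close to $b_0$, we have $m(b)=|z_\gamma(b)|$, and*
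$$\operatorname*{osc}_{\pi^{-1}(b)}\ t^{-1}|\xi_\delta|_{g^t}^{-2}=\frac{\nu_Y}{\pi}\,\frac{e^{-2\pi t\,m(b)}}{\sqrt{t\,m(b)}}\,(1+o(1)).$$

The left side vanishes for any metric which is invariant along the fiber. Finally, we return to quantization.

**Corollary 1.6.** *Let $X$ be compact, and let $L$ be a prequantum line bundle on $(X,\omega)$. Fix $N\ge1$, and let $b\in B^0$ be a Bohr–Sommerfeld point of $L^{\otimes N}$. Let $s^t_b$ be the Gaussian section (6.1). Then there is a $J^t$-holomorphic section $\vartheta^t_b$ of $L^{\otimes N}$ such that*
$$\|\vartheta_b^t-s^t_b\|_{L^2}=O(e^{-ct})$$
*for some $c>0$. The section $\vartheta^t_b/\|\vartheta_b^t\|_{L^1}$ converges to a delta-function section supported on $\pi^{-1}(b)$.*

We do not prove the whole conjecture of [GMN]. Its bound states and wall-crossing terms lie within the error of Theorem 1.4. Far from the discriminant, we do not identify $m(b)$ with the least mass in their spectrum.

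Our proofs use no gluing and no local model of the metric. They rest on two facts. First, the derivative of $\kappa_t$ along a periodic flow has a *harmonic* potential whose mean along the orbits is zero. As the orbits are short, this potential is exponentially small. Second, the fiber integral of $\kappa_t^{n+1}$ is known exactly. This controls the part of the metric which is invariant along the fiber. Near a toric point it also turns the hyperkähler condition into a linear equation with an exponentially small error.

Section 2 contains the examples and the fiber integration formula. Theorems 1.2, 1.3 and 1.4 are proved in Sections 3, 4 and 5, respectively. Section 6 treats theta functions.

### 1.3 Notations

We put $X_U=\pi^{-1}(U)$, $X_b=\pi^{-1}(b)$ and $dd^c=2i\partial\bar\partial$. Functions on $B$ are identified with their pullbacks. The constants $C$ and $c>0$ are independent of $t$ and may change from line to line. Powers of $t$ are absorbed in $e^{-ct}$ by decreasing $c$. The $C^k$-norms on $X$ are defined by $\kappa_X$. The volume form of $g^t$ is the Liouville form of $\omega$, so it is independent of $t$.

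We use the following standard consequence of interpolation. Suppose that a family of functions is bounded in every $C^l$, and is $O(e^{-at})$ in some Sobolev norm, possibly of negative order. Then on smaller sets it is $O(e^{-a't})$ in every $C^k$, for every $a'<a$.

## 2 Adiabatic families and semi-flat metrics

### 2.1 Examples

**Example 2.1.** Let $X$ be a compact irreducible hyperkähler manifold, and let $B$ be projective with Fubini–Study form $\kappa_B$. Let $\kappa_t$ be the Ricci-flat Kähler form in the class
$$t^{-1}[\kappa_X]+a_t\,t\,[\pi^*\kappa_B].$$
We choose $a_t>0$ so that the total volume is the Liouville volume of $\omega$. Then $a_t$ has a positive limit and (A1) holds. The $dd^c$-lemma gives (A2).

By Tosatti's Schwarz lemma [To, Lemma 3.1], the Ricci-flat forms in $[\pi^*\kappa_B]+s[\kappa_X]$, $0<s\le1$, dominate a fixed positive multiple of $\pi^*\kappa_B$. This gives (A3).

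**Example 2.2.** Let $(X,g)$ be the moduli space of stable Higgs bundles of coprime rank and degree on a compact Riemann surface of genus at least two, with Hitchin's complete metric [Hi1]. Let $\pi$ be the Hitchin map and $\kappa_X$ the Kähler form. Let $\lambda_t$ be multiplication of the Higgs field $\Phi$ by $t$, and put $g^t=t^{-1}\lambda_t^*g$.

Since $\lambda_t^*\Omega=t\Omega$, (A1) holds. The flow $\lambda_{e^s}$ is the gradient flow of the moment map of the holomorphic circle action, which gives (A2).

To check (A3), normalize $\|\Phi\|_{L^2}$ by the flat metric of which $g$ is the quotient. This function is $1$-Lipschitz, and it bounds the length of the generator of the scaling. Hence $\|\Phi\|_{L^2}\le Ct$ within distance $t$ of $\lambda_t(X_{U'})$. A linear coordinate $f$ of weight $d$ on the Hitchin base satisfies $|f|\le C\|\Phi\|_{L^2}^d$. The gradient estimate (3.1) below gives $|df|_g\le Ct^{d-1}$ on $\lambda_t(X_{U'})$. Since $\lambda_t^*f=t^df$, we obtain $|df|_{g^t}\le Ct^{-1/2}$ on $X_{U'}$.

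### 2.2 Flows and charges

The fields $\xi_f$ commute, are tangent to all fibers, and preserve $I$ and $\Omega$. They are complete because $\pi$ is proper. Moreover,
$$I\xi_f=\xi_{if},\qquad |\xi_f|_{g^t}=|d\operatorname{Re}f|_{g^t}.\tag{2.1}$$

For $b\in B^0$, the map $d\operatorname{Re}f\mapsto\xi_f$ identifies $T^*_bB$ with the space of translation-invariant vector fields on the torus $X_b$. We write $\xi_\alpha$ for the field which corresponds to a covector $\alpha$. Let $\Lambda_b\subset T_b^*B$ be the period lattice. By the Arnold–Liouville theorem, the local sections of $\Lambda$ are the forms $d\operatorname{Re}f$ with $f$ periodic.

Thus, locally over $B^0$, periodic functions generate an action of a $2n$-dimensional torus which is transitive on the fibers. The average $\langle\,\cdot\,\rangle$ under this action is defined globally over $B^0$.

Let $H$ be the orthogonal complement of the fibers for $\langle\kappa_X\rangle$. Let $\kappa_0$ be the $(1,1)$-form which agrees with $\langle\kappa_X\rangle$ on the fibers and has kernel $H$. We define $G$ and the charge lattice by
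$$|\alpha|_G^2=\kappa_0(\xi_\alpha,I\xi_\alpha),\qquad \Lambda_b^\sharp=\{\gamma\in T_b^*B:\ \kappa_0(\xi_\gamma,\xi_\lambda)\in\mathbb Z\ \text{ for all }\lambda\in\Lambda_b\}.$$
The characters of $X_b$ have differentials $2\pi i\,\iota_{\xi_\gamma}\kappa_0$, $\gamma\in\Lambda^\sharp_b$. So the first positive eigenvalue of the flat torus $(X_b,t^{-1}\kappa_0)$ is $4\pi^2t\operatorname{sys}(b)^2$.

### 2.3 A fiber integration formula

Let $\kappa$ be a Kähler form over an open subset of $B^0$ whose restriction to each fiber is cohomologous to $t^{-1}\kappa_X$. At a point of $X_b$, it defines two Hermitian metrics on $T_bB$. The first, $h_\kappa$, is the metric on the orthogonal complement of the fiber. The second, $v_\kappa$, is the dual of the metric $\alpha\mapsto|\xi_\alpha|_\kappa^2$.

Let $\beta(\kappa)$ be the Kähler form of the average of $h_\kappa$ over the fiber with respect to the measure $\kappa^n$. Part (3) of the next lemma is essentially Hitchin's description of the metric on a moduli space of complex Lagrangian submanifolds [Hi2].

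**Lemma 2.3.**

1. *The average of $v_\kappa$ over the fiber with respect to $\kappa^n$ is $tG$.*
2. *The form $\beta(\kappa)$ is closed. If $\kappa'=\kappa+dd^c\psi$ is Kähler, then $\beta(\kappa')-\beta(\kappa)=dd^cE$ with $|E(b)|\le\max_{X_b}|\psi|$.*
3. *We have $h_{\kappa_t}=v_{\kappa_t}$, and hence $\beta(\kappa_t)=t\kappa_G$.*
4. *If $\bar\kappa$ is the average of $\kappa_t$ under a torus generated by periodic functions, then $h_{\bar\kappa}\ge v_{\bar\kappa}$.*

*Proof.* (1) In flat coordinates, $v_\kappa\,\kappa^n$ is given by the adjugate of the matrix of $\kappa|_{X_b}$. The integrals of its entries are integrals of $\kappa^{n-1}$ against constant $(1,1)$-forms. They depend only on the cohomology class, so we may replace $\kappa$ by $t^{-1}\kappa_0$.

(2) Splitting $\kappa$ into its vertical and horizontal parts gives
$$\beta(\kappa)=\frac{\pi_*\kappa^{n+1}}{(n+1)\int_{X_b}\kappa^n}.$$
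So $\beta(\kappa)$ is closed, and we can take
$$E(b)=\frac{\sum_{j=0}^n\int_{X_b}\psi\,\kappa^j\wedge\kappa'^{\,n-j}}{(n+1)\int_{X_b}\kappa^n}.$$

(3) The dual of $h_\kappa$ is $\alpha\mapsto|\pi^*\alpha|_\kappa^2$. Now use (2.1) and (1).

(4) Inversion of positive matrices is convex, and both $\pi^*\alpha$ and $\xi_\alpha$ are invariant. Therefore $|\pi^*\alpha|^2_{\bar\kappa}$ is at most the average of $|\pi^*\alpha|^2_{\kappa_t}=|\xi_\alpha|^2_{\kappa_t}$, which is $|\xi_\alpha|^2_{\bar\kappa}$. Taking duals gives the claim. ∎

By (3), $\kappa_G$ is closed. Since $\langle\kappa_X\rangle=\kappa_0+\pi^*\beta(\langle\kappa_X\rangle)$, the form $\kappa_0$ is closed as well. Hence $\kappa^{\rm sf}_t$ is Kähler. It satisfies $h=v$, and so it has the same volume form as $\kappa_t$.

## 3 Exponential symmetry along the fiber

In this section we prove Theorem 1.2. We use two known results.

The first is Takegoshi's theorem [Ta]: for a proper surjective map from a connected Kähler manifold, the higher direct images of the canonical sheaf are torsion-free. Since $\Omega^n$ trivializes the canonical sheaf, $R^1\pi_*\mathcal O_X$ is torsion-free.

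The second is the Cheng–Yau estimate [CY]. If $u$ is harmonic on a relatively compact ball $B(x,R)$ of non-negative Ricci curvature, then
$$|\nabla u|(x)\le C_1R^{-1}\sup_{B(x,R)}|u|,\tag{3.1}$$
where $C_1$ depends only on the dimension.

Let $f$ be a periodic function on the Stein open set $U$. Put $\xi=\xi_f$, and let $\tau_s$ be its flow.

**Lemma 3.1.** *There is a smooth $g^t$-harmonic function $u$ on $X_U$ such that*
$$\mathcal L_\xi\kappa_t=dd^cu,\qquad\int_0^1u\circ\tau_s\,ds=0.$$
*For $U''\Subset U$ we have $|u|\le C/t$ on $X_{U''}$.*

*Proof.* Write $\xi=\xi'+\xi''$, with $\xi'$ of type $(1,0)$. The $(0,1)$-form $\alpha=\iota_{\xi'}\kappa_t$ is $\bar\partial$-closed. Let $\alpha_0$ be its average under the circle.

Translations act trivially on the Dolbeault cohomology of a torus. So $\alpha-\alpha_0$ is $\bar\partial$-exact on each smooth fiber, and its class in $R^1\pi_*\mathcal O_X$ vanishes over $U\cap B^0$. By torsion-freeness it vanishes over $U$. As $U$ is Stein, $\alpha-\alpha_0=\bar\partial h$ for a smooth function $h$, which we take to have mean zero along the orbits.

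The circle average of $\kappa_t$ is killed by $\mathcal L_\xi$. Hence
$$\mathcal L_\xi\kappa_t=\partial\bar\partial h+\bar\partial\partial\bar h=dd^c\operatorname{Im}h .$$
Put $u=\operatorname{Im}h$. Since $\xi$ preserves the volume form, $dd^cu\wedge\kappa_t^{2n-1}=0$. Thus $u$ is harmonic.

To bound $u$, fix $x\in X_{U''}$. The flows of $\xi$ and $I\xi$ give a holomorphic map from the cylinder $\mathbb C/\mathbb Z$ into the compact fiber through $x$. The pullback $\tilde h$ of $h$ is bounded and has mean zero on each circle. We have $\alpha(\xi'')=\frac i2|\xi|^2_{g^t}$, so (2.1) and (A3) give $|\partial\tilde h/\partial\bar\zeta|\le C/t$, where $\zeta$ is the coordinate on the cylinder.

A bounded function with mean zero on each circle is the convolution of its $\bar\zeta$-derivative with the kernel $\cot\pi\zeta+i\operatorname{sgn}\operatorname{Im}\zeta$. This kernel is integrable on the cylinder. Hence $|\tilde h|\le C/t$. ∎

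**Proposition 3.2.** *For $U'\Subset U$ we have $\sup_{X_{U'}}|u|=O(e^{-ct})$.*

*Proof.* The statement is local over $B$, so we may embed $U$ in a Euclidean space. Let $U_r$ be the $r$-neighborhood of $U'$ in $U$, and fix $r_0>0$ with $U_{2r_0}\Subset U$. By (A3) and (2.1), there is $C_0$ such that $|\xi|_{g^t}$ and $|d\pi|_{g^t}$ are at most $C_0t^{-1/2}$ over $U_{2r_0}$. Put
$$S(r)=\sup_{X_{U_r}}|u|,\qquad R=2C_0C_1t^{-1/2},\qquad C_2=2C_0^2C_1 .$$

Let $r\le r_0$, and let $t$ be large. A ball of radius $R$ centered in $X_{U_r}$ lies over $U_{r+C_2/t}$, so it is relatively compact. By (3.1),
$$|\nabla u|\le C_1R^{-1}S(r+C_2/t)\quad\text{on }X_{U_r}.$$
Each orbit lies in a fiber, has length at most $C_0t^{-1/2}$, and contains a zero of $u$. Therefore
$$S(r)\le\tfrac12\,S(r+C_2/t).$$
We iterate this $\lfloor r_0t/C_2\rfloor$ times and use Lemma 3.1. ∎

*Proof of Theorem 1.2.* We have $\tau_s^*\kappa_t-\kappa_t=dd^c\int_0^su\circ\tau_{s'}\,ds'$. Composing the generating circles, we see that for each $\tau\in T$ the form $\tau^*\kappa_t-\kappa_t$ has a potential of size $O(e^{-ct})$ on $X_{U'}$, which depends smoothly on the flow times. Averaging gives $\psi_t$. The $T$-average of $\psi_t$ is pluriharmonic, so we may subtract it.

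Finally, $|\mathcal L_\xi g^t|\le C|\nabla^2u|$. Bochner's formula and two integrations by parts, with cutoffs pulled back from $B$, bound $\|\nabla^2u\|_{L^2}$ by $C\|u\|_{L^2}$ on a slightly larger set. ∎

## 4 The smooth fibers

In this section we prove Theorem 1.3. We first obtain exponential decay at some rate, and then improve the rate.

### 4.1 Comparison with the semi-flat metric

Apply Theorem 1.2 to the $2n$-dimensional torus over small balls in $B^0$. This gives $\kappa_t=\langle\kappa_t\rangle+dd^c\psi_t$ with $\langle\psi_t\rangle=0$. The function $\psi_t$ is unique, since pluriharmonic functions are constant on the fibers. So it is defined on all of $X_{B^0}$.

By (A2), $\langle\kappa_t\rangle-t^{-1}\langle\kappa_X\rangle$ is locally $dd^c$ of an invariant function, and so is pulled back from the base. Hence $\langle\kappa_t\rangle=t^{-1}\kappa_0+\pi^*\beta(\langle\kappa_t\rangle)$. By Lemma 2.3,
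$$\beta(\langle\kappa_t\rangle)=t\kappa_G-dd^cE_t,\qquad |E_t(b)|\le\max_{X_b}|\psi_t| .$$
Therefore
$$\kappa_t=\kappa^{\rm sf}_t+dd^c\varphi_t,\qquad\varphi_t=\psi_t-E_t.\tag{4.1}$$

We use the following case of Savin's small perturbation theorem [Sa], combined with Schauder estimates; compare its use in [Li]. Let $\kappa$ be a Kähler form on a neighborhood of a closed ball in $\mathbb C^d$. Suppose that $\kappa+dd^c\phi$ is a Kähler form with the same volume form, and that $\sup|\phi|$ is small enough in terms of $\kappa$. Then $\|\phi\|_{C^k}\le C_k\sup|\phi|$ on the concentric ball of half the radius.

**Lemma 4.1.** *For each compact $A\subset B^0$ there is $c_A>0$ such that $\|\varphi_t\|_{C^k(X_A)}=O(e^{-c_At})$ for all $k$.*

*Proof.* The kernel $H$ of the closed form $\kappa_0$ is integrable and $I$-invariant. Choose a leaf over a small ball $D$ with coordinates $z$. Starting from this leaf, the flows of the fields $\xi_{z_j}$ give holomorphic coordinates $(z,w)\in D\times\mathbb C^n$ on the universal cover of $X_D$.

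The angle variables are real-linear in $w$, and their level sets are the leaves of $H$. In these variables $\kappa_0$ has constant coefficients, because it is invariant and closed.

As in [GTZ], substitute $w=tw'$. Then $\kappa_t^{\rm sf}$ becomes $t(\kappa_0+\pi^*\kappa_G)$, and $t^{-1}\kappa_t$ becomes
$$\kappa_0+\pi^*\kappa_G+dd^c(\varphi_t/t).$$
It has the same volume form as the fixed form $\kappa_0+\pi^*\kappa_G$. By Theorem 1.2 and (4.1), $\varphi_t$ is exponentially small. Savin's theorem therefore applies on a fixed ball in the variables $(z,w')$. For large $t$ this ball covers whole fibers. ∎

**Remark 4.2.** The $g^t$-orthogonal complement of the fibers is Lagrangian for $\Omega$. By Lemma 4.1 it converges to $H$, so $H$ is Lagrangian too. Together with $h=v$, this shows that $\kappa_t^{\rm sf}$, $\operatorname{Re}\Omega$, $\operatorname{Im}\Omega$ satisfy the quaternionic relations. They are closed, so they define a hyperkähler metric.

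### 4.2 The rate of decay

We use Agmon's method [Ag].

*Proof of Theorem 1.3.* Write $\psi=\psi_t$, and put $\Xi=\sum_{j=0}^{2n-1}\kappa_t^j\wedge\langle\kappa_t\rangle^{2n-1-j}$. The form
$$dd^c\psi\wedge\Xi=\kappa_t^{2n}-\langle\kappa_t\rangle^{2n}$$
is invariant along the fiber, while $\langle\psi\rangle=0$. So $\int\chi^2\psi\,dd^c\psi\wedge\Xi=0$ for every compactly supported Lipschitz function $\chi$ on $B^0$. Integration by parts gives
$$\int d(\chi\psi)\wedge d^c(\chi\psi)\wedge\Xi=\int\psi^2\,d\chi\wedge d^c\chi\wedge\Xi .$$

Suppose that $\chi$ is supported in a fixed compact set $A$. Over $A$, both $\kappa_t$ and $\langle\kappa_t\rangle$ equal $(1+o(1))\kappa_t^{\rm sf}$, by Lemma 4.1. On the left side we keep only the derivatives along the fiber and use the first eigenvalue of the fiber. This yields
$$4\pi^2t\int\operatorname{sys}^2\chi^2\psi^2\le(1+o(1))\,t^{-1}\int|d\chi|_G^2\,\psi^2.\tag{4.2}$$

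Choose $\mu'$ with $\mu<\mu'<m(b)$. By the definition of $m$, there are a compact set $A$, a number $\eta>0$, and a Lipschitz function $\rho\ge0$ supported in $A$ such that
$$|d\rho|_G\le(1-\eta)\operatorname{sys},\qquad\rho(b)>\mu'.$$
Put $\chi=e^{2\pi t\rho}-1$ in (4.2). We get
$$\|\operatorname{sys}\cdot\chi\psi\|_{L^2}\le(1-\eta+o(1))\,\|\operatorname{sys}\cdot(\chi+1)\psi\|_{L^2(X_A)}.$$
Hence $\|\chi\psi\|_{L^2}$ is bounded. So the $L^2$-norm of $\psi$ is $O(e^{-2\pi\mu't})$ over a neighborhood of $b$.

By Lemma 4.1, $\varphi_t$ and $\psi=\varphi_t-\langle\varphi_t\rangle$ are bounded in every $C^l$. Interpolation bounds $\sup|\psi|$, and hence $\sup|\varphi_t|$, with any exponent less than $\mu'$. A second interpolation gives the $C^k$-estimates. ∎

## 5 The instanton correction

In this section we prove Theorem 1.4 and Corollary 1.5. Let $b_0$ be a toric point, and let $U$ be a small coordinate ball around it. We write $\bar\kappa=\bar\kappa_t$ for the average under the $n$-dimensional torus $T$.

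**Example 5.1.** A fiber of type $I_k$ of an elliptic K3 surface lies over a toric point. The coordinate is the period of the vanishing cycle. Taking products, we obtain toric points for the Hilbert scheme of $n$ points on such a surface: choose $n$ distinct fibers, each smooth or of type $I_k$.

In Example 2.2, an integral spectral curve whose singularities are nodes defines a toric point. As coordinates we take the periods of the Liouville form over the vanishing cycles and over $a$-cycles of the normalization, up to additive constants. A curve with one node gives the situation of Corollary 1.5.

### 5.1 The torus action

The functions $\bar\kappa(\xi_a,\xi_{a'})$ are constant by invariance. They vanish, as we see by integrating over an orbit in a smooth fiber. So $\xi_a$ is orthogonal to $I\xi_{a'}$ everywhere. It follows that the critical points of $\pi$ are exactly the points with a stabilizer of positive dimension.

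**Lemma 5.2.** *After shrinking $U$, the following hold.*

1. *There are finitely many components $Y$, and $\pi(Y)=U\cap\{z_{\delta_Y}=0\}$.*
2. *There is a finite union $\Sigma$ of linear subspaces of codimension at least two such that each point of $(U\cap\Delta)\smallsetminus\Sigma$ lies on exactly one of these hyperplanes, and every critical point over it lies on some $Y$.*
3. *At such a critical point, choose a basis of $\mathbb Z^n$ with $\delta_Y=e_1$. Then there are holomorphic coordinates $(p,q,z_2,\dots,z_n,w_2,\dots,w_n)$ in which*
$$z_1=pq,\qquad\xi'_{e_1}=2\pi i\,(p\,\partial_p-q\,\partial_q),\qquad\xi'_{e_j}=\partial_{w_j}\quad(j\ge2).$$

*Proof.* Let $Z$ be a component of the fixed set of a subtorus, and let $k$ be the dimension of its generic stabilizer. Then $Z$ is a holomorphic symplectic submanifold.

The stabilizer acts symplectically on the normal space with finite kernel, so $\operatorname{codim}Z\ge2k$. The orbits in $Z$ are isotropic, so $\dim Z\ge2(n-k)$. Thus $\operatorname{codim}Z=2k$. Moreover, $\pi|_Z$ has generic rank $n-k$ and takes values in an affine subspace of codimension $k$. By properness, its image is the intersection of this subspace with $U$.

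The family of all $Z$ is locally finite. After shrinking $U$, it is finite and all the subspaces contain the origin. The $Y$ are those $Z$ with $k=1$. Let $\Sigma$ be the union of the subspaces with $k\ge2$ and of the intersections of distinct hyperplanes. This proves (1) and (2).

For (3), the weights of the circle on the normal bundle of $Y$ are opposite. They are $\pm1$ because the action is effective. Choose a circle-invariant complex transversal to the fields $\xi_{e_2},\dots,\xi_{e_n}$. Linearize the circle action on it, and extend the coordinates by the flows. The Hamiltonian $z_1$ of the circle is then $pq$ times an invariant unit, which we absorb in $q$. ∎

Let $\mathbb T$ be the torus $\mathbb R^n/\Gamma^*$, where $\Gamma^*$ is dual to $\Gamma$. The closed forms
$$dy_j=t\,\iota_{\xi_{e_j}}\bar\kappa$$
have periods in $\Gamma^*$ on a smooth fiber.

The fundamental group of a smooth fiber surjects onto that of $X_U$. Indeed, $\pi_1(U\smallsetminus\Delta)$ is generated by meridians of the hyperplanes. By Lemma 5.2(3), these lift to boundaries of discs $\{q=\text{const}\}$.

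So we obtain a smooth map $y\colon X_U\to\mathbb T$. For $\gamma\in\Gamma$ we put $e_\gamma=e^{2\pi i\gamma\cdot y}$. For $b\notin\Delta$, the map $y\colon X_b/T\to\mathbb T$ is a local diffeomorphism and an isomorphism on fundamental groups. Hence it is a diffeomorphism. It sends the normalized measure $\bar\kappa^n$ to the Haar measure.

This gives (1.1), where $tV$ and $tW$ are the matrices of $v_{\bar\kappa}$ and $h_{\bar\kappa}$. We denote their Fourier coefficients with respect to $e_\gamma$ by $V_\gamma(z)$ and $W_\gamma(z)$. By Lemma 2.3(1), $V_0=G$.

### 5.2 A linear equation

The next lemma is the usual Legendre transform construction for torus-invariant Kähler metrics [HKLR, PP].

**Lemma 5.3.** *Over $U\smallsetminus\Delta$, the tensor $\partial V_{ij}/\partial y_k$ is totally symmetric, and*
$$t^2\frac{\partial^2W_{ij}}{\partial y_k\partial y_l}+4\frac{\partial^2V_{kl}}{\partial z_i\partial\bar z_j}=0.\tag{5.1}$$

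*Proof.* Take local holomorphic coordinates $(z,w)$ with $w_j=\theta_j+ir_j$ and $\xi_{e_j}=\partial/\partial\theta_j$. The matrix $\partial y_j/\partial r_k=V^{-1}$ is symmetric, so $y=\partial P/\partial r$ for a function $P(z,r)$. The closed form $t\bar\kappa-dd^cP$ is annihilated by the vertical vectors. After adding a function of $z$ to $P$, we have $t\bar\kappa=dd^cP$.

Let $Q(z,y)=r\cdot y-P$ be the Legendre transform. Then $V_{kl}=Q_{y_ky_l}$. The horizontal metric is a Schur complement, which gives
$$t^2W=4\bigl(P_{z\bar z}-P_{zr}P_{rr}^{-1}P_{r\bar z}\bigr)=-4Q_{z\bar z}.$$
Both claims follow. ∎

For an invariant hyperkähler metric we would have $W=V$, and (5.1) would be a linear equation for $V$. The following estimate is the substitute for this equality. It holds up to the singular fibers.

**Proposition 5.4.** *The matrix $R=W-V$ is non-negative. For $U_1\Subset U$,*
$$\int_{U_1\smallsetminus\Delta}\operatorname{tr}R_0=O(e^{-ct}),$$
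*where $R_0$ is the average of $R$ over $\mathbb T$ and the integral is taken with respect to the Lebesgue measure.*

*Proof.* Non-negativity is Lemma 2.3(4). Apply the other parts of that lemma to $\kappa_t=\bar\kappa+dd^c\psi_t$. They show that the $(1,1)$-form associated with $tR_0$ is
$$\beta(\bar\kappa)-t\kappa_G=\beta(\bar\kappa)-\beta(\kappa_t)=-dd^cE,\qquad|E(b)|\le\max_{X_b}|\psi_t|.$$
So $-E$ is plurisubharmonic on $U\smallsetminus\Delta$, and it is locally bounded on $U$. It therefore extends plurisubharmonically to $U$. The mass of its Laplacian on $U_1$ is bounded by a constant times the supremum of $|E|$ on a slightly larger set. This is $O(e^{-ct})$ by Theorem 1.2. ∎

By total symmetry, for $\gamma\ne0$ we can write $V_\gamma=h_\gamma\,\gamma\otimes\gamma$ with a scalar function $h_\gamma(z)$. Take the $\gamma$-th Fourier coefficient of (5.1), and then the trace in $i,j$. With the Euclidean Laplacian $\nabla^2_z$, we obtain
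$$\bigl(\nabla_z^2-4\pi^2t^2|\gamma|^2\bigr)h_\gamma=4\pi^2t^2\operatorname{tr}R_\gamma\quad\text{on }U\smallsetminus\Delta.\tag{5.2}$$
Here $|\gamma|$ is the Euclidean norm. Since $R\ge0$ and $V>0$, we have
$$|\operatorname{tr}R_\gamma|\le\operatorname{tr}R_0,\qquad|\gamma|^2|h_\gamma|\le\operatorname{tr}G.\tag{5.3}$$
The zeroth Fourier coefficient of (5.1) shows that the entries of $G$ are pluriharmonic.

### 5.3 The source on the discriminant

We now fix $t$ and compute the singularities of $V_\gamma$ along $\Delta$.

**Lemma 5.5.** *Near a point of $\{z_\delta=0\}\smallsetminus\Sigma$, where $\delta$ is one of the $\delta_Y$, the following hold.*

1. *If $\gamma\notin\mathbb R\delta$, then $V_\gamma$ is bounded.*
2. *If $\gamma\in\mathbb R\delta$, including $\gamma=0$, then*
$$V_\gamma=\frac{1}{2\pi}\log\frac1{|z_\delta|}\sum_{Y:\ \delta_Y=\pm\delta}\nu_Y\,\overline{e_\gamma(Y)}\ \delta\otimes\delta+O(1).$$

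*Proof.* Let $dw_1,\dots,dw_n$ be the holomorphic one-forms on $X_b$ dual to the fields $\xi'_{e_j}$. For $a\in\mathbb R^n$, put $dw_a=\sum a_j\,dw_j$. On the fiber, $\bar\kappa=t^{-1}\sum(V^{-1})_{ij}\,d\theta_i\wedge dr_j$. Hence
$$V_\gamma(a,a)=\frac{t^{n-1}}{\operatorname{vol}X_b}\int_{X_b}\bar e_\gamma\,\frac i2\,dw_a\wedge d\bar w_a\wedge\frac{\bar\kappa^{n-1}}{(n-1)!}.\tag{5.4}$$
Away from the critical points, the contribution to this integral is bounded.

Near a critical point, use Lemma 5.2(3). The fiber is $\{pq=z_1\}$, and $dw_1=dp/(2\pi ip)$, while $dw_2,\dots,dw_n$ are smooth. If $a\cdot\delta=0$, the integral is therefore bounded. When $\gamma\notin\mathbb R\delta$, we can choose such an $a$ with $a\cdot\gamma\ne0$. Then $h_\gamma$ is bounded, which proves (1).

For (2), we have
$$\int_{|z_1|\le|p|\le1}\frac i2\,dw_1\wedge d\bar w_1=\frac1{2\pi}\log\frac1{|z_1|}.$$
Replace the smooth coefficients in (5.4) by their values at $p=q=0$. The error is bounded, because $(|p|+|q|)/|p|^2$ has bounded integral over this annulus. For the same reason, the terms which contain only one of $dw_1$ and $d\bar w_1$ have bounded integral.

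A partition of unity along $Y$ now shows that $Y$ contributes
$$\frac{(a\cdot\delta)^2}{2\pi}\log\frac1{|z_\delta|}\cdot\frac{t^{n-1}}{\operatorname{vol}X_b}\int_{Y\cap X_{b'}}\bar e_\gamma\,\frac{\bar\kappa^{n-1}}{(n-1)!}+O(1),$$
where $b'$ is the point $(0,z_2,\dots,z_n)$. The function $e_\gamma$ is constant on $Y$, since $\xi_\gamma$ vanishes there. By (A2), $\bar\kappa$ is cohomologous to $t^{-1}\kappa_X$. So the last factor is $\nu_Y\overline{e_\gamma(Y)}$. ∎

Taking $\gamma=0$, we see that
$$G-\frac1{2\pi}\sum_Y\nu_Y\,\delta_Y\otimes\delta_Y\,\log\frac1{|z_{\delta_Y}|}\tag{5.5}$$
is pluriharmonic off $\Delta$ and locally bounded off $\Sigma$. It extends pluriharmonically to $U\smallsetminus\Sigma$, and then to $U$, since $\Sigma$ has codimension at least two. In particular, $G$ has at most logarithmic growth.

*Proof of Theorem 1.4.* Fix balls $U'\Subset U_1\Subset U$. For $\gamma\ne0$, write the Fourier coefficient of (1.2) as $V_\gamma^{\rm inst}=h^{\rm inst}_\gamma\,\gamma\otimes\gamma$. Then
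$$V^{\rm inst}_\gamma=\frac1{2\pi}K_0(2\pi t|z_\gamma|)\sum_{Y:\ \gamma\in\mathbb R\delta_Y}\nu_Y\,\overline{e_\gamma(Y)}\,\delta_Y\otimes\delta_Y .$$
Off $\Delta$, the function $h_\gamma^{\rm inst}$ solves the homogeneous equation associated with (5.2). Put $f_\gamma=h_\gamma-h_\gamma^{\rm inst}$.

Recall that $K_0(x)=-\log x+O(1)$ as $x\to0$. By Lemma 5.5, for fixed $t$ the function $f_\gamma$ is locally bounded on $U\smallsetminus\Sigma$. By (5.3) and (5.5), it has at most logarithmic growth near $\Sigma$, and
$$|\gamma|^2\|f_\gamma\|_{L^1(U_1)}\le C\tag{5.6}$$
uniformly in $t$ and $\gamma$.

We claim that $f_\gamma$ satisfies (5.2) on $U$ in the sense of distributions. The right side is locally integrable by Proposition 5.4. Near a point of $\Delta\smallsetminus\Sigma$, multiply a test function by a cutoff of the form $\chi(\log|z_\delta|/\log\eta)$. Its gradient and Laplacian tend to zero in $L^1$ as $\eta\to0$, and $f_\gamma$ is bounded. So the equation holds on $U\smallsetminus\Sigma$. The set $\Sigma$ has real codimension at least four and $f_\gamma$ lies in every $L^p_{\rm loc}$. Ordinary cutoffs therefore remove $\Sigma$ as well.

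Put $\lambda=2\pi t|\gamma|$, so that $\lambda\ge ct$. The Green function of $-\nabla_z^2+\lambda^2$ on $\mathbb C^n$ is positive and has total mass $\lambda^{-2}$. It and its gradient are $O(e^{-c\lambda})$ beyond any fixed positive distance from the origin. Apply it to $f_\gamma$ times a cutoff which is supported in $U_1$ and equals one near the closure of $U'$. This gives
$$\|f_\gamma\|_{L^1(U')}\le\lambda^{-2}\,4\pi^2t^2\,\|\operatorname{tr}R_\gamma\|_{L^1(U_1)}+Ce^{-c\lambda}\|f_\gamma\|_{L^1(U_1)}.$$
By (5.3), (5.6) and Proposition 5.4,
$$\|V_\gamma-V_\gamma^{\rm inst}\|_{L^1(U')}\le Ce^{-ct}\quad\text{for all }\gamma\in\Gamma,\tag{5.7}$$
with $C$ and $c$ independent of $\gamma$. For $\gamma=0$ the difference is zero.

Now let $A\subset U'\smallsetminus\Delta$ be compact. By (5.7), $V-V^{\rm inst}$ is $O(e^{-ct})$ in a Sobolev norm of negative order near $A\times\mathbb T$. By Proposition 5.4, $W-V$ is $O(e^{-ct})$ in $L^1$. By Theorem 1.2, $\psi_t$ is $O(e^{-ct})$ in $C^0$. None of these exponents depends on $A$.

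On the other hand, Lemma 4.1 shows that $V$, $W$ and $\psi_t$ are bounded in every $C^l$ over a neighborhood of $A$. Here we use that $\psi_t$ is $\varphi_t$ minus its $T$-average, and that $y$ is exponentially close to a linear coordinate on each fiber. The function $V^{\rm inst}$ is bounded in every $C^l$ there too. Interpolation proves the theorem with $c/2$ in place of $c$. ∎

### 5.4 Sharpness

*Proof of Corollary 1.5.* Here $V^{\rm inst}=G+F\,\delta\otimes\delta$, where
$$F=\frac{\nu_Y}\pi\sum_{\ell\ge1}K_0(2\pi\ell t|z_\gamma|)\cos\bigl(2\pi\ell\,\gamma\cdot(y-y(Y))\bigr).$$
We have $|\xi_\delta|^2_{\bar g^t}=t^{-1}V^{-1}(\delta,\delta)$. The formula for the inverse of a rank-one perturbation and Theorem 1.4 give
$$t^{-1}|\xi_\delta|^{-2}_{g^t}=\frac1{G^{-1}(\delta,\delta)}+F+O(e^{-ct})$$
on $X_b$. Take $b$ so close to $b_0$ that $2\pi|z_\gamma(b)|<c$. Since $K_0(x)\sim\sqrt{\pi/2x}\,e^{-x}$ as $x\to\infty$, we obtain the stated oscillation with $|z_\gamma(b)|$ in place of $m(b)$. Theorem 1.3 then forces $m(b)\le|z_\gamma(b)|$.

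For the opposite inequality, we first compute $\operatorname{sys}$ near $b_0$. By (A3), the lengths $|d\operatorname{Re}z_j|_G$ are bounded. By (5.5),
$$\frac{c}{\log(1/|z_\gamma|)}\le|\gamma|_G^2\le\frac{C}{\log(1/|z_\gamma|)} .$$
We show that the charges outside $\mathbb Z\gamma$ have length bounded below.

If $\gamma'\in\Gamma\smallsetminus\mathbb Z\gamma$, then $|a\cdot\gamma'|\ge1$ for some $a$ in a fixed basis of $\Gamma^*\cap\delta^\perp$. For these $a$, the quantity $G(a,a)$ is bounded by (5.5). So $|\gamma'|_G^2\ge1/G(a,a)\ge c$. If a charge does not lie in $\Gamma$, then its $\kappa_0$-pairing with some $\xi_{e_j}$ is a non-zero integer, because the orbits are Lagrangian in the fiber. Its length is again bounded below.

Thus, on a small ball $U_2$ around $b_0$,
$$\operatorname{sys}=|\gamma|_G=\bigl|d|z_\gamma|\bigr|_G .$$
In particular, $|z_\gamma|$ is $1$-Lipschitz there for the metric $\operatorname{sys}^2G$.

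Put $s_0=|z_\gamma(b)|$, and consider a path from $b$ of length at most $s_0-\eta$ in this metric, where $\eta>0$. As long as it stays in $U_2$, we have $|z_\gamma|\ge s_0-s$ after length $s$. So its Euclidean length is at most
$$C\int_0^{s_0}\sqrt{\log(1/s)}\,ds .$$
If $b$ is close to $b_0$, the path therefore stays in a fixed compact subset of $U_2$, and in $\{|z_\gamma|\ge\eta\}$. Hence $m(b)\ge s_0-\eta$ for every $\eta>0$. ∎

## 6 Theta functions

In this section we prove Corollary 1.6. The curvature of $L$ is $-2\pi i\omega$.

By Remark 4.2, the leaves of $H$ are Lagrangian. So near $X_b$ there are action-angle coordinates $(x,\theta)$, with $2n$ components each, and a trivialization of $L$, such that
$$\omega=\sum dx_j\wedge d\theta_j,\qquad H=\{d\theta=0\},\qquad\nabla=d-2\pi i\,x\cdot d\theta .$$
The Bohr–Sommerfeld point $b$ is given by $x=l/N$ for some $l\in\mathbb Z^{2n}$.

Write $G=\sum G_{jk}(x)\,dx_j\,dx_k$. The semi-flat polarization is invariant along the fiber, and its $(0,1)$-tangent space is spanned by the vectors
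$$\partial_{x_j}+it\sum_kG_{jk}\,\partial_{\theta_k}.$$
This is the setting of [Y, Section 3.3]. The polarization is integrable by Remark 4.2, so $\partial G_{jk}/\partial x_i$ is totally symmetric. Hence there is a function $\rho$ near $b$ with
$$d\rho=\sum_{j,k}G_{jk}\,(x_k-l_k/N)\,dx_j,\qquad\rho(b)=0 .$$
It has a non-degenerate minimum at $b$.

Choose a cutoff $\chi(x)$ which equals one near $b$ and is supported where $\rho>0$ except at $b$. Define
$$s_b^t=\chi(x)\exp\bigl(-2\pi Nt\,\rho(x)+2\pi i\,l\cdot\theta\bigr).\tag{6.1}$$
The exponential factor is the solution of the semi-flat Cauchy–Riemann equation found in [Y], from which the theta functions of that paper are built.

*Proof of Corollary 1.6.* On the support of $d\chi$ we have $\rho\ge c>0$. On the support of $\chi$, Theorem 1.3 shows that $J^t$ differs from the semi-flat polarization by $O(e^{-ct})$. Therefore
$$\|\bar\partial_{J^t}s^t_b\|_{L^2(g^t)}=O(e^{-ct}).$$

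The metric $g^t$ is Ricci-flat, and $L^{\otimes N}$ has curvature $-2\pi iN\omega$. By the Bochner–Kodaira formula, the $\bar\partial$-Laplacian on $(0,1)$-forms with values in $L^{\otimes N}$ is bounded below by a positive constant independent of $t$. So the orthogonal projection $\vartheta^t_b$ of $s_b^t$ to the holomorphic sections satisfies $\|\vartheta^t_b-s^t_b\|_{L^2}=O(e^{-ct})$.

By Laplace's method, $\|s_b^t\|_{L^1}$ is comparable to $t^{-n}$. The exponentially small difference is thus negligible after normalization. For every continuous section $s$ of $L^{\otimes N}$, we conclude that
$$\lim_{t\to\infty}\int_X\Bigl\langle s,\frac{\vartheta^t_b}{\|\vartheta_b^t\|_{L^1}}\Bigr\rangle\,d\mathrm{vol}=\int_{X_b}\bigl\langle s,e^{2\pi i\,l\cdot\theta}\bigr\rangle\,|d\theta| .$$
The section $e^{2\pi i\,l\cdot\theta}$ is covariant constant on $X_b$, so the right side is the required delta-function section. ∎

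## References

[Ag] S. Agmon, *Lectures on exponential decay of solutions of second-order elliptic equations*, Princeton University Press, 1982.

[BFMN] T. Baier, C. Florentino, J. Mourão, J. Nunes, Toric Kähler metrics seen from infinity, quantization and compact tropical amoebas, *J. Differential Geom.* 89 (2011).

[CVZ] G. Chen, J. Viaclovsky, R. Zhang, Collapsing Ricci-flat metrics on elliptic K3 surfaces, arXiv:1910.11321.

[CY] S.-Y. Cheng, S.-T. Yau, Differential equations on Riemannian manifolds and their geometric applications, *Comm. Pure Appl. Math.* 28 (1975).

[DJZ] V. Datar, A. Jacob, Y. Zhang, Adiabatic limits of anti-self-dual connections on collapsed K3 surfaces, arXiv:1809.08583.

[DN] D. Dumas, A. Neitzke, Asymptotics of Hitchin's metric on the Hitchin section, *Comm. Math. Phys.* 367 (2019).

[F] L. Fredrickson, Exponential decay for the asymptotic geometry of the Hitchin metric, *Comm. Math. Phys.* 375 (2020).

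[FMSW] L. Fredrickson, R. Mazzeo, J. Swoboda, H. Weiss, Asymptotic geometry of the moduli space of parabolic $SL(2,\mathbb C)$-Higgs bundles, *J. London Math. Soc.* 106 (2022).

[FZ] L. Fredrickson, M. Zimet, Hyperkähler manifolds from Riemann–Hilbert problems I: Ooguri–Vafa-like model geometries, preprint, 2025.

[GMN] D. Gaiotto, G. Moore, A. Neitzke, Four-dimensional wall-crossing via three-dimensional field theory, *Comm. Math. Phys.* 299 (2010).

[GTZ] M. Gross, V. Tosatti, Y. Zhang, Collapsing of abelian fibered Calabi–Yau manifolds, *Duke Math. J.* 162 (2013).

[GW] M. Gross, P. M. H. Wilson, Large complex structure limits of K3 surfaces, *J. Differential Geom.* 55 (2000).

[Ha] K. Hattori, Spectral convergence in geometric quantization on K3 surfaces, arXiv:2011.11833.

[HY] K. Hattori, M. Yamashita, Spectral convergence in geometric quantization: the case of non-singular Lagrangian fibrations, arXiv:1912.07994.

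[HT] H.-J. Hein, V. Tosatti, Smooth asymptotics for collapsing Calabi–Yau metrics, *Comm. Pure Appl. Math.* 78 (2025).

[Hi1] N. Hitchin, The self-duality equations on a Riemann surface, *Proc. London Math. Soc.* 55 (1987).

[Hi2] N. Hitchin, The moduli space of complex Lagrangian submanifolds, *Asian J. Math.* 3 (1999).

[HKLR] N. Hitchin, A. Karlhede, U. Lindström, M. Roček, Hyperkähler metrics and supersymmetry, *Comm. Math. Phys.* 108 (1987).

[Li] Y. Li, Strominger–Yau–Zaslow conjecture for Calabi–Yau hypersurfaces in the Fermat family, *Acta Math.* 229 (2022).

[MSWW] R. Mazzeo, J. Swoboda, H. Weiss, F. Witt, Asymptotic geometry of the Hitchin metric, *Comm. Math. Phys.* 367 (2019).

[Mo] T. Mochizuki, Asymptotic behaviour of the Hitchin metric on the moduli space of Higgs bundles, preprint, 2023.

[OV] H. Ooguri, C. Vafa, Summing up Dirichlet instantons, *Phys. Rev. Lett.* 77 (1996).

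[PP] H. Pedersen, Y. S. Poon, Hamiltonian constructions of Kähler–Einstein metrics and Kähler metrics of constant scalar curvature, *Comm. Math. Phys.* 136 (1991).

[Sa] O. Savin, Small perturbation solutions for elliptic equations, *Comm. Partial Differential Equations* 32 (2007).

[SZ] S. Sun, R. Zhang, Collapsing geometry of hyperkähler 4-manifolds and applications, *Acta Math.* 233 (2024).

[Ta] K. Takegoshi, Higher direct images of canonical sheaves tensorized with semi-positive vector bundles by proper Kähler morphisms, *Math. Ann.* 303 (1995).

[To] V. Tosatti, Adiabatic limits of Ricci-flat Kähler metrics, *J. Differential Geom.* 84 (2010).

[TZ] V. Tosatti, Y. Zhang, Collapsing hyperkähler manifolds, arXiv:1705.03299.

[Y] T. Yoshida, Adiabatic limit, theta function, and geometric quantization, *SIGMA* 20 (2024), 065, arXiv:1904.04076.
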